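\documentclass[a4paper,11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Bf}{\mathfrak{B}}
\newcommand{\lto}{\rightsquigarrow}

\title{Cube-root bounds on the front fluctuations of spatial $\Lambda$-Fleming-Viot growth processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$-parent spatial $\Lambda$-Fleming-Viot process describes an expanding population whose front can retreat locally when $k$ is finite. Louvet and V\'eber showed that it spreads linearly in time, and the planar front is expected to have the exponents of the Kardar-Parisi-Zhang class.

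We prove the upper bounds given by these exponents, for isotropic reproduction events, every $k\in\{2,3,\ldots,\infty\}$ and every dimension $d\geq2$. Up to logarithmic factors, a point at distance $x$ from the initial half-space becomes occupied within $x^{1/3}$ of a deterministic time $\nu x$, and its ancestral lineages stay within $x^{2/3}$ of a straight line. The occupation times of two such points at distance $r$ from each other differ by at most $r^{1/2}$. We also obtain a shape theorem with error $t^{1/3}$, up to the same kind of factor. The proof uses no exact formula and no invariant measure. It rests on a comparison for the dual process: a unit lateral shift of one of two starting points can be traded for a fair random delay. Matching lower bounds are not proved.
\end{abstract}

\tableofcontents

\section{Introduction}

This article is about the size of the random fluctuations of an expanding population front. The models are the $k$-parent and $\infty$-parent spatial $\Lambda$-Fleming-Viot processes (SLFV) of \cite{Lou}, whose linear growth was established in \cite{LV}. We shall show that their fronts fluctuate no more than the Kardar-Parisi-Zhang (KPZ) theory \cite{KPZ} predicts in the plane. The main case of interest is that of finite $k$, in which individuals die and the process is not a first-passage percolation model.

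\subsection{The $k$-parent SLFV and its lineages}

Fix $d\geq2$, $k\in\{2,3,\ldots,\infty\}$ and $\delta\in(0,1]$. Let $\mu$ be a finite nonzero measure on the set of open ellipsoids centred at $0$ with all semi-axes in $[\delta,1]$. We assume that \emph{$\mu$ is invariant under rotations}. Balls of a fixed radius are the basic example.

Let $\Pi$ be a Poisson point process of \emph{events} $(t,z,\Bf)$ with intensity $dt\otimes dz\otimes\mu(d\Bf)$ and $t\in\R$. The event $(t,z,\Bf)$ has \emph{centre} $z$ and \emph{area} $z+\Bf$. It carries $k$ \emph{parents}, which are independent uniform points of its area. At an event, the whole area becomes occupied if at least one parent is occupied, and becomes empty otherwise.

Formally, a \emph{lineage} is a right-continuous step function $\gamma:[s,t]\to\R^d$ with the following property for all $u\in(s,t]$. If $\gamma(u)$ lies in the area of an event occurring at time $u$, then $\gamma(u-)$ is a parent of that event; otherwise $\gamma(u-)=\gamma(u)$. We write $(s,x)\to(t,y)$ if a lineage joins these two points, and we then call $(t,y)$ a \emph{descendant} of $(s,x)$. The occupied region started from a Borel set $A$ is
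\[
\eta^A_t=\{y:\ (0,x)\to(t,y)\text{ for some }x\in A\}.
\]
Its indicator function is the density of the SLFV given by the Poisson construction of \cite{Lou,LV}.

\subsection{Fluctuations of random growth}

For $k=\infty$, Louvet and V\'eber \cite{LV} proved a law of large numbers for the time needed to reach $(x,0)$ from a half-plane. For finite $k$, they bounded by $Cx/t$ the probability that this point is empty at time $t$. They pointed to the KPZ class and left open the effect of the fluctuations of the interface. For $k=\infty$, Louvet and Roberts \cite{LR} showed that the bulk advances at the same speed as the front, and the simulations of Igelbrink and Louvet \cite{IL} give a fluctuation exponent close to $1/3$. The biological motivation is the formation of genetic sectors in growing colonies \cite{HHRN}, whose width is limited by the wandering of lineages.

In the plane, the KPZ prediction is that hitting times fluctuate like $x^\chi$ and optimal paths wander like $x^\xi$, with $\chi=1/3$ and $\xi=2/3$. These values solve the two relations $\chi=2\xi-1$ and $\xi=2\chi$. The first comes from the curvature of the limit shape, see \cite{NP,Cha}. The second expresses that the interface has diffusive increments. It is the main obstacle when no explicit invariant measure is available, as discussed in \cite{BS,KSZ}.

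In first-passage percolation, the classical bounds are $x^{1/2}$ \cite{Kes} and its logarithmic improvement \cite{BKS}. For rotationally invariant models, the bound $x^{1/2-\varepsilon}$ is due to Basu, Sidoravicius and Sly \cite{BSS} in the plane, and to Armstrong and Bou-Rabee \cite{AB} in all dimensions. According to \cite[Section~1.1]{KSZ}, very recent preliminary preprints by Armstrong and by Bou-Rabee, Yang and Zhang report convergence to the directed landscape for some planar first- and last-passage models. We have not seen these preprints and cannot compare their methods with ours. Since the $\infty$-parent SLFV is a continuum first-passage model, they may well bear on the case $k=\infty$.

For growth with deaths, such as the Williams-Bjerknes model \cite{BG}, KPZ behaviour has been observed numerically \cite{FTH}. We know of no earlier cube-root bound for a model of this kind in two or more space dimensions. One difficulty is that a delayed copy of the population meets different events, so that changing a single event can change a hitting time by a large amount.

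\subsection{Cube-root bounds for the $k$-parent SLFV}

Our first result says that lineages fill a space-time cone, up to an error of the order of the cube root of the distance. We write $B(x,r)$ for the open Euclidean ball.

\begin{thm}\label{thm:cone}
There exists $\nu\in(0,\infty)$ such that, for $n$ large enough and $\lambda=(\log n)^{31}$, the following holds with probability at least $1-e^{-(\log n)^2}$. For all $s,t\in[0,n]$ and $x,y\in B(0,n)$:
\begin{itemize}
\item[(i)] if $(s,x)\to(t,y)$, then $t-s\geq\nu|x-y|-\lambda(1+|x-y|)^{1/3}$;
\item[(ii)] if $(s,x)$ has a descendant at time $s+\lambda$ and $t-s\geq\nu|x-y|+\lambda(1+|x-y|)^{1/3}$, then $(s,x)\to(t,y)$.
\end{itemize}
\end{thm}

Let us now start from the half-space $H=\{y:y_1<0\}$, as in \cite{LV}. Because the front can retreat, two times are attached to a point $y\notin H$:
\[
\tau(y)=\inf\{t:y\in\eta^H_t\}\qquad\text{and}\qquad\bar\tau(y)=\sup\{t:y\notin\eta^H_t\}.
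\]

\begin{thm}\label{thm:front}
Let $W_x=\{y:y_1=x,\ |y|\leq2x\}$ and $\Lambda=(\log x)^{63}$. For $x$ large enough, with probability at least $1-e^{-(\log x)^2/2}$, we have for all $y,z\in W_x$:
\begin{itemize}
\item[(i)] $\nu x-\Lambda x^{1/3}\leq\tau(y)\leq\bar\tau(y)\leq\nu x+\Lambda x^{1/3}$;
\item[(ii)] every lineage that starts in $H$ at time $0$ and ends at $y$ by time $\bar\tau(y)$ stays within distance $\Lambda x^{2/3}$ of the line $y+\R e_1$;
\item[(iii)] $\bar\tau(y)-\tau(z)\leq\Lambda(1+|y-z|)^{1/2}$.
\end{itemize}
\end{thm}

Taking $y=z$ in (iii), we see that backtracking at a given location lasts at most a power of $\log x$. If the initial individuals carry neutral types, inherited from occupied parents, then (ii) shows that the points of $W_x$ first occupied by descendants of a single initial location form a set of diameter at most $2\Lambda x^{2/3}$. For a population started from a bounded region, we obtain the following shape theorem.

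\begin{thm}\label{thm:shape}
Let $A$ be bounded. Almost surely on the event that $\eta^A$ never dies out, for all large $t$,
\[
B\big(0,\ t/\nu-t^{1/3}(\log t)^{32}\big)\subset\eta^A_t\subset B\big(0,\ t/\nu+t^{1/3}(\log t)^{32}\big).
\]
\end{thm}

\begin{rem}
A linear change of coordinates covers the case where all events have the same elliptical shape, which is the case simulated in \cite{LV}. We do not treat general anisotropic $\mu$. The exponents $1/3$, $2/3$ and $1/2$ are expected to be optimal for $d=2$, but we prove upper bounds only. The powers of the logarithm are not optimised.
\end{rem}

The new ingredient is Proposition~\ref{prop:shift}. Start the dual process from two points at lateral distance $L$, and record when it reaches a distant half-space. Bringing the points one unit closer does not increase the mean of this time, provided one of them is also given a fair random delay of polylogarithmic size. After $L$ such steps, the two points coincide and the total delay is about $\sqrt L$. If $L$ exceeds the wandering of optimal paths, the two original hitting times are essentially independent, so their fluctuations $\Delta$ satisfy $\Delta\lesssim\sqrt L$. At distance $r$, isotropy allows us to take $L\approx\sqrt{r\Delta}$, whence $\Delta\lesssim r^{1/3}$.

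The other tools have known origins. We use the express chain of \cite{LV}, a restart argument in the spirit of \cite{BG}, and Harris' correlation inequality \cite{Har}. The control of wandering through curvature follows \cite{NP,New}. Disjoint strips are used to create independence in \cite{Cha}, and inductions on the scale for isotropic models appear in \cite{BSS,AB}.

The paper is organised as follows. Section~\ref{sec:first} introduces the dual paths and proves rough versions of the two parts of Theorem~\ref{thm:cone}. Section~\ref{sec:shift} contains the comparison between lateral shifts and delays. In Section~\ref{sec:induction} we carry out the induction on the scale, and in Section~\ref{sec:main} we deduce the three theorems. Throughout, $c$ and $C$ denote positive constants which depend only on $d,k,\delta,\mu$ and may change from line to line.

\section{Dual paths and first estimates}\label{sec:first}

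\subsection{The \emph{backwards in time} picture}

The law of $\Pi$ is invariant under time reversal, and we shall mostly work in reversed time. A \emph{path} is a right-continuous step function $\gamma$ with the following property. If $\gamma(u-)$ lies in the area of an event occurring at time $u$, then $\gamma(u)$ is a parent of that event; otherwise $\gamma(u)=\gamma(u-)$. We write $(s,x)\lto(t,y)$ if a path joins these points.

Paths are lineages read backwards, and the points reached from $x$ form the $k$-parent ancestral process of \cite{Lou}. (The two descriptions differ in which end of a time interval is included. An arbitrarily small change of the endpoints removes this difference, and we ignore it.) Paths can be restricted, concatenated and prolonged for ever, and their jumps are shorter than $2$. The \emph{displacement} of a path on $[s,t]$ is $|\gamma(t)-\gamma(s)|$.

From now on, $n$ is a large integer and
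\[
\ell=\lceil(\log n)^{10}\rceil,\qquad q_0=e^{-(\log n)^3},\qquad Q=[-n^3,n^3]\times B(0,n^3).
\]
We call $(t,y)$ \emph{mature} if it is the endpoint of a path of duration $2\ell$.

\begin{prop}\label{prop:good}
There are constants $C_0,\kappa\geq2$ and an event $\G$ with $\Pp(\G^c)\leq q_0$ on which:
\begin{itemize}
\item[(G1)] every path on $[s,t]$ that starts in $Q$ has displacement at most $C_0(t-s+\ell)$;
\item[(G2)] if $(t,y)\in Q$ is mature and $t-s\geq\frac\kappa2|x-y|+2\ell$, then $(s,x)\lto(t,y)$.
\end{itemize}
\end{prop}

The proof is given at the end of the next subsection.

\subsection{Growth estimates for the forward process}

We shall repeatedly use a \emph{covering bound}. An event whose centre lies in a cube of diameter less than $\delta$ covers that cube. Hence, for $R,b\geq1$, with probability at least $1-CR^{d+1}e^{-cb}$, every point of $B(0,R)$ is covered by an event during every time interval of length $b$ contained in $[-R,R]$.

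\begin{lem}\label{lem:speed}
For $u\geq1$, with probability at least $1-Ce^{-u}$, every lineage or path that is in $B(0,d)$ at some time $s\in[0,1]$ satisfies $|\gamma(t)-\gamma(s)|\leq C(t+u)$ for all $t\geq s$.
\end{lem}

\begin{proof}
The successive jumps of $\gamma$ use events with increasing times. The first centre lies in $B(0,d+1)$, and consecutive centres are within distance $2$. The expected number of such sequences of $j$ events in $[0,t]$ is at most $(Ct)^j/j!$. This is at most $e^{-t-u}$ if $j$ is a large enough multiple of $t+u$. It remains to sum over integers $t$.
\end{proof}

\begin{lem}\label{lem:double}
There is $K\geq2$ such that, for all $R\geq1$, with probability at least $1-Ce^{-cR}$,
\[
B(0,2R)\subset\eta_t^{B(0,R)}\qquad\text{for all }t\in[KR,3KR].
\]
\end{lem}

\begin{proof}
Follow a path $Y$ from $y$ which, at each jump, chooses among the first two parents the one closer to $0$. It jumps at a constant rate. Given the shape $\Bf$ of the event, the two possible increments are $p_1-p_0$ and $p_2-p_0$, with $p_0,p_1,p_2$ independent and uniform in $\Bf$. For every unit vector $e$,
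\[
\E\min_{i=1,2}(p_i-p_0)\cdot e=-\tfrac12\E|(p_1-p_2)\cdot e|\leq-c.
\]
For a small $\theta>0$, the generator $\mathcal L$ of $Y$ therefore satisfies $\mathcal Lf\leq-cf+C$, where $f(y)=e^{\theta|y|}$. Thus $\E f(Y_t)\leq e^{-ct}f(y)+C$. For $K$ large, $|y|\leq2R+2$ and $t\geq(K-1)R$, we get
\[
\Pp\big(y\notin\eta_t^{B(0,R)}\big)\leq\Pp(|Y_t|\geq R)\leq Ce^{-\theta R}.
\]
By Mecke's formula, with probability at least $1-CR^{d+1}e^{-\theta R}$, every event in $[(K-1)R,3KR]\times B(0,2R+1)$ has an occupied first parent. By the covering bound, we may also assume that every point of $B(0,2R)$ is covered during $[(K-1)R,KR]$. At any time in $[KR,3KR]$, the last event that covered such a point has then left it occupied.
\end{proof}

\begin{lem}\label{lem:survive}
Let $\kappa=8K$, and let $B(0,\delta)\subset A\subset B(0,1)$. With probability at least $1-Ce^{-c\ell^{1/3}}$, either $\eta^A_\ell=\emptyset$, or $B(0,2t/\kappa)\subset\eta^A_t$ for all $t\geq\ell$.
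\end{lem}

\begin{proof}
We first define a \emph{trial} started from $B(0,\delta)$ at time $0$. Let $R_0$ be a large constant, $R_j=2^jR_0$ and $t_j=1+K(R_j-R_0)$.

Let $G_{-1}$ be the event that $\eta_1^{B(0,\delta)}\supset B(0,R_0)$. It has positive probability. Indeed, choose $z_0=0,z_1,\ldots,z_m$ in $B(0,R_0+1)$, with consecutive points within $\delta/4$, such that the balls $B(z_i,\delta/2)$, $i\geq1$, cover $B(0,R_0)$. It suffices that exactly $m$ events have their centre in $B(0,R_0+4)$ during $[0,1]$, the $i$-th having its centre within $\delta/4$ of $z_i$ and its first parent within $\delta/4$ of $z_{i-1}$.

For $j\geq0$, let $G_j$ be the event that the process started from $B(0,R_j)$ at time $t_j$ contains $B(0,2R_j)$ throughout $[t_{j+1},t_{j+2}]$. These events are independent of $G_{-1}$, and $\Pp(G_j^c)\leq Ce^{-cR_j}$ by Lemma~\ref{lem:double}. The failure time $\zeta$ of the trial is $1$ if $G_{-1}$ fails. Otherwise it is $t_{j+2}$ for the first $j$ such that $G_j$ fails, and $\infty$ if there is none. It is a stopping time, and for $R_0$ large,
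\[
\Pp(\zeta=\infty)\geq c,\qquad\Pp(u\leq\zeta<\infty)\leq Ce^{-cu}.
\]
If $\zeta=\infty$, the process contains $B(0,t/(3K))$ at every time $t\geq t_1$.

Run a first trial inside $\eta^A$. After each failure, wait for the next event with an occupied parent, and start a new trial from the ball of radius $\delta$ around its centre. Let $b=\lceil\ell^{1/3}\rceil$. By the strong Markov property, Lemma~\ref{lem:speed} and the covering bound, the following all hold outside an event of probability $Ce^{-cb}$:
\begin{itemize}
\item there are fewer than $b$ failures, and each failed trial lasts less than $b$;
\item $\eta^A_t\subset B(0,C(t+b))$ for all $t$;
\item each point of $B(0,C\ell)$ is covered during every subinterval of $[0,\ell]$ of length $b$.
\end{itemize}
If $\eta^A_\ell\neq\emptyset$, some lineage from $A$ exists on $[0,\ell]$. In each of these subintervals it is affected by an event, which has an occupied parent. Each waiting time is thus at most $b$, and a successful trial starts before time $2b^2$, within distance $Cb^2$ of $0$. Since $b^2=o(\ell)$, it covers $B(0,t/(4K))$ at all times $t\geq\ell$.
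\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
Property (G1) follows from Lemma~\ref{lem:speed} with $u=\ell$ and a union bound over unit cells.

For (G2), consider an event $(t',z,\Bf)$ in reversed time. The set of points $x$ such that a path from $(t'-u,x)$ is in $z+\Bf$ just before $t'$ is, as a function of $u$, a copy of the forward process started from $z+\Bf$. By Mecke's formula, we may assume that the conclusion of Lemma~\ref{lem:survive} holds for all events within distance $2\ell$ of $Q$. We also assume the covering bound with $b=\ell$ and $R=2n^3$. The total failure probability is at most $n^Ce^{-c\ell^{1/3}}\leq q_0$.

Let $(t,y)\in Q$ end a path of duration $2\ell$. The last event $(t',z,\Bf)$ affecting this path has $t'\geq t-\ell$. The point $y$ is one of its parents, and is not covered during $(t',t]$. The forward process attached to this event is nonempty at $u=\ell$. It therefore contains $x$ at $u=t'-s$, because $t'-s\geq\frac\kappa2|x-y|+\ell>\frac\kappa2|x-z|$. Hence $(s,x)\lto(t,y)$.
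\end{proof}

\subsection{Modifying paths}

All the space-time points used below have coordinates at most $n^{5/2}$, and so lie well inside $Q$. The next lemma is stated for such points.

\begin{lem}\label{lem:modify}
There is a constant $C_1$ such that, on $\G$:
\begin{itemize}
\item[(a)] for every $(t,z)$, there is a mature point $(t,y)$ with $|y-z|\leq C_1\ell$;
\item[(b)] if $\phi:[s,t]\to\R^d$ is $\kappa^{-1}$-Lipschitz, some path from $(s,\phi(s))$ stays within distance $C_1\ell$ of $\phi$ on $[s,t]$;
\item[(c)] if $\gamma$ is a path on $[s,t]$ and $(t',y)$ is mature, then $(s',x)\lto(t',y)$ whenever
\[
s'\leq s-\kappa|x-\gamma(s)|-C_1\ell\qquad\text{and}\qquad t'\geq t+\kappa|y-\gamma(t)|+C_1\ell.
\]
\end{itemize}
\end{lem}

\begin{proof}
(a) Any path from $(t-2\ell,z)$ is within $3C_0\ell$ of $z$ at time $t$.

(b) Extend $\phi$ by a constant after time $t$, and let $D=6\kappa C_0\ell+4\ell$. For $j\geq1$, choose a mature point at time $s+jD$ within $3C_0\ell$ of $\phi(s+jD)$. Starting from $(s,\phi(s))$, consecutive points are within distance $D/\kappa+6C_0\ell$. They are therefore joined by (G2). By (G1), the resulting path stays within $C\ell$ of $\phi$.

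(c) Prolong $\gamma$ until time $t+2\ell$. The point $(s+2\ell,\gamma(s+2\ell))$ is mature. By (G1) and (G2), it can be reached from $(s',x)$, and $(t',y)$ can be reached from $(t+2\ell,\gamma(t+2\ell))$.
\end{proof}

\subsection{A correlation inequality}

The following lemma is an instance of Harris' theorem \cite{Har}. We include the short argument.

\begin{lem}\label{lem:harris}
Let $A_1,A_2$ be bounded countable sets and let $O$ be a Borel set. The two events ``no path from $\{0\}\times A_i$ is in $O$ at time $1$'', $i=1,2$, are nonnegatively correlated.
\end{lem}

\begin{proof}
In forward time, these are the events $N_i=\{A_i\cap\eta_1^O=\emptyset\}$. By Lemma~\ref{lem:speed} and a passage to the limit, we may discard the events centred outside a large ball, so that $\eta^O$ jumps at a bounded rate. The martingale $M^i_t=\Pp(N_i\,|\,\eta^O_t)$ has finite variation and is a nonincreasing function of the set $\eta^O_t$. At each event, this set either increases or decreases. The jumps of $M^1$ and $M^2$ thus never have opposite signs, and $\mathrm{Cov}(M^1_1,M^2_1)=\E\sum_{t\leq1}\Delta M^1_t\Delta M^2_t\geq0$.
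\end{proof}

\section{Trading a lateral shift for a random delay}\label{sec:shift}

Fix $\rho\in[0,2n]$ and let $H_\rho=\{x:x_1\geq\rho\}$. For integers $y$ and $a$, let $T(y,a)$ be the first \emph{integer} time at which a path from $(0,0)$ or from $(a,ye_2)$ is in $H_\rho$. We set $M=n^2$ and
\[
\Phi(y,a)=\E\big[T(y,a)\wedge M\big].
\]

\begin{prop}\label{prop:shift}
There is a positive integer $\epsilon\leq C\ell$ such that, for all integers $|y|,|a|\leq n^2$,
\[
\Phi(y,a)\geq\frac{\Phi(y-1,a+\epsilon)+\Phi(y-1,a-\epsilon)}2-n^5q_0.
\]
\end{prop}

The proof, at the end of Section~\ref{subsec:embed}, does not use isotropy. We let the two sources evolve with independent events and keep only the particles close to the front. The resulting process is at least as fast as the original one. It also occupies a region that is thin in the time direction, so that its two halves fit into a single Poisson process once one of them is shifted in time.

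\subsection{A two-colour process}

Write $(a_1,x^1)=(0,0)$ and $(a_2,x^2)=(a,ye_2)$ for the two sources. Let $\Pi^1,\Pi^2$ be independent copies of $\Pi$, with good events $\G^1,\G^2$. Let $h=C_2\ell$, where the integer $C_2$ is large compared with $\kappa^2C_0C_1$.

We define bounded countable sets $\xi^1_j,\xi^2_j$ for $j\in\Z$, and write $\xi_j=\xi^1_j\cup\xi^2_j$. They are empty for $j\leq j_0:=\min(0,a)-1$. For $j>j_0$, let $\hat\xi^i_j$ be the set of points reached at time $j$ by $\Pi^i$-paths from $\{j-1\}\times\xi^i_{j-1}$, together with $x^i$ if $j=a_i$. Then set
\begin{align*}
\sigma_j(z)&=\inf\{m+\kappa|p-z|:\ m<j,\ p\in\xi_m\},\\
\xi^i_j&=\{z\in\hat\xi^i_j:\ \sigma_j(z)\geq j-h\},
\end{align*}
with $\inf\emptyset=\infty$. In words, a particle is removed if it is late by more than $h$ compared with what either colour could have achieved by moving at the slow speed $1/\kappa$. When finite, $\sigma_j$ is $\kappa$-Lipschitz, and it is nonincreasing in $j$. Finally, let
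\[
T^i=\min\{j:\xi^i_j\cap H_\rho\neq\emptyset\},\qquad T^*=T^1\wedge T^2.
\]
We only consider times up to $2n^2$. The next lemma shows that the surviving particles form a barrier around the region where removals take place.

\begin{lem}\label{lem:barrier}
On $\G^1\cap\G^2$, if $j'\leq j$ are integers with $\sigma_j(z)+1\leq j'\leq\sigma_j(z)+h/2$, then $\xi_{j'}$ contains a point within distance $C_1\ell$ of $z$.
\end{lem}

\begin{proof}
Choose $m<j$, a colour $i$ and $p\in\xi^i_m$ with $m+\kappa|p-z|\leq\sigma_j(z)+1$. Let $\phi$ start from $p$ at time $m$, move straight to $z$ at speed $1/\kappa$, and then stay there. In particular $\phi(j')=z$. By Lemma~\ref{lem:modify}(b), a $\Pi^i$-path $\gamma$ from $(m,p)$ stays within $C_1\ell$ of $\phi$. For every integer $u\in(m,j']$, we have $\kappa|\phi(u)-z|\leq(\sigma_j(z)+1-u)_+$, and so
\[
\sigma_u(\gamma(u))\geq\sigma_j(\gamma(u))\geq\min\{\sigma_j(z),u-1\}-\kappa C_1\ell\geq u-h/2-\kappa C_1\ell\geq u-h.
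\]
Thus $\gamma$ is never removed, and $\gamma(j')\in\xi_{j'}$.
\end{proof}

\subsection{Comparison with the dual process}

\begin{lem}\label{lem:faster}
For every integer $t\leq M$, we have $\Pp(T(y,a)\leq t)\leq\Pp(T^*\leq t)+Cn^2q_0$.
\end{lem}

\begin{proof}
We may assume $t>j_0$. Take $\Pi$ independent of $(\Pi^1,\Pi^2)$. We shall use the two-colour dynamics until time $j$, and $\Pi$ afterwards. For $j\leq t$, let $O_j$ be the set of points $x$ such that a $\Pi$-path from $(j,x)$ is in $H_\rho$ at some integer time in $[j,t]$. Let $I_j$ be the event that $x^i\in O_{a_i}$ for some source with $j<a_i\leq t$. With $\hat\xi_j=\hat\xi^1_j\cup\hat\xi^2_j$, define
\begin{align*}
F_j&=\{T^*\leq j\}\cup\{\xi_j\cap O_j\neq\emptyset\}\cup I_j,\\
\hat F_j&=\{T^*\leq j-1\}\cup\{\hat\xi_j\cap O_j\neq\emptyset\}\cup I_j.
\end{align*}
Then $F_{j_0}=\{T(y,a)\leq t\}$ and $F_t=\{T^*\leq t\}$. It suffices to prove that
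\begin{equation}\label{eq:step}
\Pp(F_{j-1})\leq\Pp(\hat F_j)\leq\Pp(F_j)+3q_0.
\end{equation}

For the first inequality, condition on $\Pi^1,\Pi^2$ up to time $j-1$ and on $\Pi$ after time $j$. This determines $\xi^1_{j-1},\xi^2_{j-1}$, $O_j$ and the event $\{T^*\leq j-1\}\cup I_{j-1}$. If this event occurs, so do $F_{j-1}$ and $\hat F_j$. Otherwise, both say that a path from $\xi^1_{j-1}$ or from $\xi^2_{j-1}$ is in $O_j$ one unit of time later. In $F_{j-1}$ the two colours use the same Poisson process, and in $\hat F_j$ they use independent ones. Lemma~\ref{lem:harris} gives the inequality.

For the second, we show that $\hat F_j\subset F_j$ on $\G\cap\G^1\cap\G^2$. The only case to consider is that of a removed particle $x\in O_j$. Then $\sigma_j(x)<j-h$, and some $\Pi$-path $\gamma$ from $(j,x)$ is in $H_\rho$ at an integer time $m\in[j,t]$.

Suppose first that $\sigma_j(\gamma(m))\leq j-h/4$. The point $z=\gamma(m)+C_1\ell e_1$ satisfies $\sigma_j(z)\leq j-2$. Lemma~\ref{lem:barrier} with $j'=\lceil\sigma_j(z)\rceil+1$ gives a point of $\xi_{j'}$ in $H_\rho$. Hence $T^*\leq j$.

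Otherwise, let $u\leq m$ be the first time at which $\sigma_j(\gamma(u))>j-h/4$, and let $z=\gamma(u)$. Jumps are shorter than $2$, so $\sigma_j(z)\leq j-h/4+2\kappa$. Lemma~\ref{lem:barrier} with $j'=j$ gives $p\in\xi_j$ with $|p-z|\leq C_1\ell$. On the other hand $|z-x|\geq3h/(4\kappa)$, so (G1) and the choice of $h$ give
\[
u-j\geq\frac{3h}{4\kappa C_0}-\ell\geq\kappa C_1\ell+2\ell.
\]
The point $(u,z)$ is thus mature for $\Pi$, and $(j,p)\lto(u,z)$ by (G2). Following $\gamma$ after time $u$ shows that $p\in O_j$. This proves \eqref{eq:step}.
\end{proof}

\subsection{Fitting the two colours into one Poisson process}\label{subsec:embed}

Set $\epsilon=h+\lceil8\kappa C_0\ell\rceil$.

\begin{lem}\label{lem:embed}
For each choice of sign, there is a coupling under which, on $\G^1\cap\G^2$,
\[
T(y-1,a\pm\epsilon)\wedge M\leq\min\{T^1,\ T^2\pm\epsilon,\ M\}.
\]
\end{lem}

\begin{proof}
Let $Z_j$ be the union of the cubes $z+[0,1)^d$, $z\in\Z^d$, that come within distance $3C_0\ell$ of $\xi_j$. Consider the space-time region and vector
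\[
\mathcal R=\bigcup_{j_0\leq j<2n^2}(j,j+1]\times Z_j,\qquad w=(\pm\epsilon,-e_2).
\]
We claim that $\mathcal R$ and $\mathcal R+w$ are always disjoint. If they were not, there would be $j$ and points $p\in\xi_j$, $p'\in\xi_{j+\epsilon}$ with $|p-p'|\leq7C_0\ell$. Since $p'$ was not removed,
\[
j+\epsilon-h\leq\sigma_{j+\epsilon}(p')\leq j+7\kappa C_0\ell,
\]
which contradicts the choice of $\epsilon$.

Build a point process $\Pi'$ as follows, an event being located by its time and centre. On $\mathcal R$, use the events of $\Pi^1$. On $\mathcal R+w$, use the events of $\Pi^2$ located in $\mathcal R$, translated by $w$. Elsewhere, use a third independent copy of $\Pi$.

Then $\Pi'$ has the law of $\Pi$. To see this, perform the construction in the order of increasing $j$. The set $Z_j$ is determined by $\Pi^1,\Pi^2$ up to time $j$. Given this information, the contents of the unit cells of $(j,j+1]\times Z_j$ in $\Pi^1$ and in $\Pi^2$ are independent Poisson samples. They are copied into unit cells of $\Pi'$ which have not been filled before, by the claim and because $w$ has integer coordinates. At each step we thus assign fresh independent samples to new cells, chosen on the basis of the past. After the remaining cells have been filled, all cells have independent contents with the correct law.

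Every point of $\xi^i_m$ is the endpoint of a $\Pi^i$-path from $(a_i,x^i)$ that lies in $\xi^i_j$ at each integer time $j$. By (G1), this path stays within $2C_0\ell$ of $\xi_j$ during $(j,j+1]$. All events that could affect it are therefore located in $\mathcal R$. For $i=1$, it is a $\Pi'$-path from $(0,0)$. For $i=2$, its translate by $w$ is a $\Pi'$-path from $(a\pm\epsilon,(y-1)e_2)$. Since $H_\rho$ is invariant under translation by $e_2$, the inequality follows, with its left-hand side computed from $\Pi'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shift}]
The function $u\mapsto\min\{T^1,T^2+u,M\}$ is concave. Averaging the two inequalities of Lemma~\ref{lem:embed} therefore gives
\[
\tfrac12\big(\Phi(y-1,a+\epsilon)+\Phi(y-1,a-\epsilon)\big)\leq\E[T^*\wedge M]+Cn^2q_0.
\]
Summing Lemma~\ref{lem:faster} over $j_0<t<M$ gives $\E[T^*\wedge M]\leq\Phi(y,a)+Cn^4q_0$.
\end{proof}

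\section{Induction on the scale}\label{sec:induction}

Let $T_\rho$ be the first integer time at which a path from $(0,0)$ is in $H_\rho$, and let $m(\rho)$ be its smallest median. The function $m$ is nondecreasing and does not depend on $n$. By (G1) and Lemma~\ref{lem:modify}(b), on $\G$ and for $\rho\leq2n$,
\begin{equation}\label{eq:apriori}
\rho/C_0-\ell\leq T_\rho\leq\kappa\rho+C\ell.
\end{equation}
The same bounds hold for $m(\rho)$. A \emph{scale} is a number $r=2^i\ell^2\leq n$ with $i\geq0$ an integer. We set $\Delta_r=\ell^2r^{1/3}$ and consider the property
\[
\mathcal H(r,q):\qquad\Pp\big(|T_\rho-m(\rho)|>\Delta_r\big)\leq q\quad\text{for all }\rho\in[0,r].
\]

\begin{prop}\label{prop:conc}
For $n$ large enough, $\mathcal H\big(r,e^{-(\log n)^3/2}\big)$ holds at every scale $r$.
\end{prop}

The proof is at the end of this section. In the next two subsections, we assume that $\mathcal H(r,q)$ holds for some scale $r$ and some $q\in[q_0,e^{-(\log n)^2}]$.

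\subsection{Uniform bounds on paths}

\begin{lem}\label{lem:linear}
The number $\nu_r=m(r)/r$ lies in $[c,C]$, and
\begin{equation}\label{eq:linear}
|m(\rho)-\nu_r\rho|\leq C\Delta_r\qquad\text{for all }\rho\in[0,r].
\end{equation}
Moreover, on an event $\G_r\subset\G$ with $\Pp(\G_r^c)\leq n^Cq$, the following hold for all $\rho\in[0,n^2]$ and all starting points with coordinates at most $n^2$:
\begin{itemize}
\item[(A)] every path with displacement at least $\rho$ lasts at least $\nu_r\rho-C\Delta_r(1+\rho/r)$;
\item[(B)] for every unit vector $e$, some path advances by at least $\rho$ in the direction $e$, in a time at most $\nu_r\rho+C\Delta_r(1+\rho/r)$.
\end{itemize}
\end{lem}

\begin{proof}
The bounds on $\nu_r$ follow from \eqref{eq:apriori}. Let $T_\rho(j,z,e)$ be the analogue of $T_\rho$ for paths started from $(j,z)$ and the direction $e$, time and distance being counted from $(j,z)$. By isotropy, it has the law of $T_\rho$. Let $\G_r$ be the event that $\G$ holds and that $|T_\rho(j,z,e)-m(\rho)|\leq\Delta_r$ for all lattice points $(j,z)\in Q$, all integers $\rho\in[0,r]$, and all $e$ in an $n^{-2}$-net of the sphere. A union bound gives $\Pp(\G_r^c)\leq n^Cq$.

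On $\G_r$, we claim that for every $\rho\in[0,r]$:
\begin{itemize}
\item[(A$'$)] a path with displacement at least $\rho$ lasts at least $m(\rho)-2\Delta_r$;
\item[(B$'$)] from any point and in any direction, some path advances by at least $\rho$ in a time at most $m(\rho)+2\Delta_r$.
\end{itemize}
Indeed, by Lemma~\ref{lem:modify}(a) and (c), the starting point of a path can be moved by $O(\ell)$, and its endpoint pushed forward by any prescribed $O(\ell)$ in any direction, at a cost $O(\ell)\leq\Delta_r$ in duration. For (A$'$), this turns the given path into one that starts from a lattice point and, at an integer time, has advanced by at least $\lceil\rho\rceil$ in a direction of the net. For (B$'$), we apply the same operation to a path realising $T_{\lfloor\rho\rfloor}(j,z,e)$. Here $(j,z)$ is a lattice point next to the given starting point and later by $C\ell$, and $e$ is the nearest direction of the net. This path has displacement $O(n)$ by (G1), so that the error due to the net is less than $1$.

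Since $\G_r$ is not empty, (A$'$) and (B$'$) have deterministic consequences. Let $u+v\leq r$. Concatenating two paths given by (B$'$) and applying (A$'$), we get $m(u+v)\leq m(u)+m(v)+6\Delta_r$. Conversely, take a path given by (B$'$) for $u+v$, and cut it when its displacement first reaches $u$. The second piece has displacement at least $v-2$, so $m(u)+m((v-2)_+)\leq m(u+v)+6\Delta_r$. As $m(2)\leq C\ell$, we conclude that
\[
|m(u+v)-m(u)-m(v)|\leq C\Delta_r.
\]
Let $g(\rho)=m(\rho)-\nu_r\rho$, so that $g(r)=0$, and let $\|g\|=\sup_{[0,r]}|g|$. For $\rho\leq r/2$, we have $|g(\rho)|\leq|g(2\rho)|/2+C\Delta_r$. For $\rho>r/2$, we have $|g(\rho)|\leq|g(r-\rho)|+C\Delta_r$. Hence $\|g\|\leq\|g\|/2+C\Delta_r$, which proves \eqref{eq:linear}.

Finally, (B) follows by concatenating $\lceil\rho/r\rceil$ paths given by (B$'$). For (A), cut the path when its distance from the starting point first reaches $r,2r,\ldots$, up to $\rho$, and apply (A$'$) to each piece.
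\end{proof}

\subsection{From one scale to the next}

\begin{lem}\label{lem:strip}
Let $r<\rho\leq2r$. On $\G_r$, every path realising $T_\rho$ stays within distance $C\sqrt{r\Delta_r}$ of the axis $\R e_1$.
\end{lem}

\begin{proof}
By (B) and Lemma~\ref{lem:modify}, $T_\rho\leq\nu_r\rho+C\Delta_r$. Let $z=(z_1,z_\perp)\neq0$ be a point visited by such a path. By \eqref{eq:apriori} and (G1), $|z|\leq Cr$. Applying (A) before and after the visit to $z$ gives
\[
T_\rho\geq\nu_r\big(|z|+(\rho-z_1)_+\big)-C\Delta_r.
\]
Therefore $|z_\perp|^2/(2|z|)\leq|z|-z_1\leq C\Delta_r$.
\end{proof}

\begin{lem}\label{lem:next}
The property $\mathcal H(2r,n^Cq)$ holds.
\end{lem}

\begin{proof}
Only $\rho\in(r,2r]$ needs to be considered. Let $L$ be an integer of order $\sqrt{r\Delta_r}=\ell r^{2/3}$, so large that the paths of Lemma~\ref{lem:strip} stay in the slab $\{|x_2|<L/2-1\}$. Set $a=\lceil\epsilon\,\ell^{1/4}\sqrt L\rceil$. For $n$ large,
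\begin{equation}\label{eq:a}
a\leq C\ell^{7/4}r^{1/3}\leq\Delta_r.
\end{equation}
We estimate $\Phi(L,a)$ from both sides.

Restrict the paths from $(0,0)$ to the above slab, and those from $(a,Le_2)$ to its translate by $Le_2$. The two restricted hitting times depend on disjoint sets of events, and so are independent. By Lemma~\ref{lem:strip}, each agrees with its unrestricted version outside an event of probability $n^Cq$. If $T,T'$ are independent copies of $T_\rho$, we obtain
\begin{equation}\label{eq:upper}
\Phi(L,a)\leq\E\min\{T,\ T'+a,\ M\}+n^Cq.
\end{equation}

In the other direction, let $S$ be a simple symmetric random walk. Since $a+\epsilon L\leq n^2$, we can apply Proposition~\ref{prop:shift} $L$ times and get
\[
\Phi(L,a)\geq\E\,\Phi(0,a+\epsilon S_L)-n^6q_0.
\]
By Hoeffding's inequality, $\Pp(a+\epsilon S_L<a/2)\leq e^{-\sqrt\ell/8}\leq q_0$.

Now let $a'\geq a/2$, and note that $a/\ell\to\infty$. On $\G$, any path from $(a',0)$ is at time $a'+2\ell$ at a mature point within $3C_0\ell$ of the origin. This point is reached from $(0,0)$ by (G2). The path cannot have visited $H_\rho$ earlier, because $\rho>\ell^2$. The second source is therefore redundant, that is, $T(0,a')=T_\rho$ on $\G$. Using $|\Phi|\leq n^2$ for the other values of $a+\epsilon S_L$, we find
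\begin{equation}\label{eq:lower}
\Phi(L,a)\geq\E[T\wedge M]-n^7q_0.
\end{equation}

The random variable $T\wedge M-\min\{T,T'+a,M\}$ is nonnegative, and it is at least $1$ when $T'+a<T\leq M$. Hence \eqref{eq:upper}, \eqref{eq:lower} and \eqref{eq:apriori} give $\Pp(T>T'+a)\leq n^Cq$. By independence and the definition of a median,
\[
\Pp\big(|T-m(\rho)|>a\big)\leq4\,\Pp(T>T'+a)\leq n^Cq.
\]
We conclude with \eqref{eq:a}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conc}]
At the first scale $r=\ell^2$, we have $\Delta_r=\ell^{8/3}$, and $\mathcal H(r,q_0)$ follows from \eqref{eq:apriori}. Lemma~\ref{lem:next} is then applied at most $2\log n$ times. The error probability never exceeds $n^{2C\log n}q_0\leq e^{-(\log n)^3/2}$, so it stays in the allowed range.
\end{proof}

\section{Proofs of the main results}\label{sec:main}

\subsection{The space-time cone}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
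Let $\rho$ be large and $\rho\leq\rho'\leq2\rho$. Applying \eqref{eq:linear} at the largest scale for $n=\lceil4\rho\rceil$, we get
\[
\Big|\frac{m(\rho)}\rho-\frac{m(\rho')}{\rho'}\Big|\leq C(\log\rho)^{20}\rho^{-2/3}.
\]
Thus $m(\rho)/\rho$ converges to some $\nu\in(0,\infty)$, at this same rate. In particular, for any large $n$ and every scale $r$, we have $|\nu_r-\nu|\leq C\Delta_r/r$.

We work in reversed time, on the intersection of the events $\G_r$ over all scales. It has probability at least $1-e^{-(\log n)^2}$. Put $\Delta(\rho)=\ell^2(\rho+\ell^2)^{1/3}$. For $\rho=O(n)$, we may use a scale comparable to $\rho+\ell^2$. Then (A) and (B) hold with $\nu$ in place of $\nu_r$ and with error term $C\Delta(\rho)$. Since $C\Delta(\rho)\leq\lambda(1+\rho)^{1/3}$ for $n$ large, part (i) follows.

For (ii), we must show that $(s,x)\lto(t,y)$ whenever $(t,y)$ is mature and $t-s\geq\nu|x-y|+\lambda(1+|x-y|)^{1/3}$. We approach $y$ in stages. Suppose that we are at distance $\rho$ from $y$, and let $e$ be the unit vector pointing to $y$. By (B), we can make a move $v$ with $v\cdot e\geq\rho/2$, in a time at most $\nu\rho/2+C\Delta(\rho)$. If $\rho\geq\ell^3$, then (G1) and (A) give $|v|\leq\rho/2+C\Delta(\rho)$. The new distance $\rho'$ to $y$ satisfies
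\[
\rho'^2=\rho^2-2\rho\,v\cdot e+|v|^2\leq|v|^2.
\]
The quantity ``current time $+\ \nu\times$ distance to $y$'' has thus increased by at most $C\Delta(\rho)$. Moreover, $\rho'\leq3\rho/4$ as long as $\rho$ exceeds a large constant times $\ell^3$.

Summing the geometric series of errors, we come within distance $C\ell^3$ of $y$ by time $s+\nu|x-y|+C\ell^2|x-y|^{1/3}$. Since $\lambda/\ell^3\to\infty$, enough time remains to reach $(t,y)$ by (G2).
\end{proof}

We return to forward time for the rest of the paper. The event just constructed is contained in $\G$, so lineages also obey the speed bound (G1) on it.

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
By the Borel-Cantelli lemma, the conclusions of Theorem~\ref{thm:cone} hold almost surely for all large $n$. Given a large $t$, take $n=\lceil Ct\rceil$ such that $\eta^A_t$ and $B(0,t/\nu)$ lie in $B(0,n)$. Part (i) gives the outer inclusion. If the process survives, some point of $A$ has a descendant at time $\lambda$, and part (ii) gives the inner inclusion.
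\end{proof}

\subsection{Growth from a half-space}

\begin{proof}[Proof of Theorem~\ref{thm:front}]
Let $n_0=\lceil C_3x\rceil$ with $C_3$ a large constant. We work on the event that the conclusions of Theorem~\ref{thm:cone} hold for every $n\geq n_0$, which has the required probability. Set $\lambda=(\log n_0)^{31}$ and $\Gamma(u)=\lambda(1+u)^{1/3}$. By (G1), lineages that end in $W_x$ before time $2\nu x$ stay in $B(0,Cx)\subset B(0,n_0)$.

(i) A lineage from $H$ to $y$ has displacement at least $x$, so $\tau(y)\geq\nu x-C\Gamma(x)$. Next, consider a lineage on $[0,\lambda]$ that ends at $y-(x+3C_0\lambda)e_1$. By (G1), it starts at a point of $H$ within distance $x+C\lambda$ of $y$. By Theorem~\ref{thm:cone}(ii), $y$ is occupied at all times between $\nu x+C\Gamma(x)$ and $n_0$. The same argument with $n=\lceil t\rceil$ shows that it is occupied at each time $t>n_0$.

(ii) Let $p$ be a point of such a lineage, visited at time $u$, and let $t\leq\nu x+C\Gamma(x)$ be its final time. Theorem~\ref{thm:cone}(i) gives
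\[
u\geq\nu p_1-C\Gamma(x)\qquad\text{and}\qquad t-u\geq\nu|y-p|-C\Gamma(x).
\]
Hence $|y-p|-(y_1-p_1)\leq C\Gamma(x)$. As $|y-p|\leq Cx$, the distance from $p$ to $y+\R e_1$ is at most $C\sqrt{x\Gamma(x)}$.

(iii) Let $\gamma$ be a lineage from $H$ at time $0$ to $z$ at time $t=\tau(z)$, and set $w(u)=z-\gamma(t-u)$. For $u\in[\lambda^2,t]$, the point $\gamma(t-u)$ is occupied at time $t-u$ and has a descendant at time $t-u+\lambda$. Since $z$ is not occupied before time $t$, the two parts of Theorem~\ref{thm:cone} give
\begin{equation}\label{eq:tight}
\big|u-\nu|w(u)|\big|\leq C\Gamma(u).
\end{equation}
Let $u\leq u'\leq\min(2u,t)$. Applying Theorem~\ref{thm:cone}(i) between times $t-u'$ and $t-u$, we get
\[
|w(u)|+|w(u')-w(u)|\leq|w(u')|+C\Gamma(u).
\]
The angle between $w(u)$ and $w(u')$ is therefore at most $C\sqrt{\Gamma(u)/u}\leq C\sqrt\lambda\,u^{-1/3}$. The angle between $w(t)$ and $e_1$ is at most $C\sqrt\lambda\,t^{-1/3}$, because $w(t)\cdot e_1\geq x$ and $|w(t)|\leq x+C\Gamma(x)$. Summing over dyadic values of $u$, we find that the component of $w(u)$ orthogonal to $e_1$ has length at most $C\sqrt\lambda\,u^{2/3}$.

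Now take $u=|y-z|^{3/2}+\lambda^2$. If $u>t$, then $|y-z|^{1/2}\geq cx^{1/3}$, and the claim follows from the bounds obtained in the proof of (i). Otherwise, since $y-z$ is orthogonal to $e_1$ and has length at most $u^{2/3}$,
\[
|y-\gamma(t-u)|\leq|w(u)|+\frac{C\sqrt\lambda\,u^{2/3}|y-z|+|y-z|^2}{2|w(u)|}\leq|w(u)|+C\sqrt\lambda\,u^{1/3}.
\]
By \eqref{eq:tight} and Theorem~\ref{thm:cone}(ii), $y$ is occupied at all times between $t+C\Gamma(u)$ and $n_0$. It is occupied after $n_0$ by (i). Hence
\[
\bar\tau(y)-\tau(z)\leq C\Gamma(u)\leq C\lambda^2(1+|y-z|)^{1/2},
\]
and $C\lambda^2\leq\Lambda$ for $x$ large.
\end{proof}

\end{document}
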